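\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bt}{\boxtimes}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\wt}{{\rm wt}\,}
\newcommand{\1}{{\bf 1}}
\newcommand{\tb}{\tilde\beta}
\newcommand{\pf}{\noindent{\bf Proof: \,}}

\begin{document}

\title[Rationality of VOAs with positive conformal weights]{Rationality of $C_2$-cofinite vertex operator algebras with positive conformal weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
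Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type. We prove that $V$ is rational if every irreducible $V$-module other than $V$ has positive conformal weight. No unitarity, rigidity or semisimplicity of Zhu's algebra is assumed. Without the positivity assumption, we prove that if $V$ is self-dual and its module category is rigid, then the least conformal weight is attained by a projective irreducible module.
\end{abstract}
\maketitle

\section{Introduction}

Zhu's theorem on modular invariance \cite{Z} has two main hypotheses, rationality and $C_2$-cofiniteness, and the relation between them is a basic problem in the theory of vertex operator algebras. For simple, finitely strongly generated vertex operator algebras of CFT type, Dong, Gao, Ren and Zhu recently proved that rationality implies $C_2$-cofiniteness \cite{DGRZ}. The converse is false, as the triplet algebras show \cite{AM}.

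Several additional conditions are known to make a simple self-dual $C_2$-cofinite vertex operator algebra $V$ of CFT type rational. McRae proved that it is enough for Zhu's algebra $A(V)$ to be semisimple \cite{Mc}. Wang and Yang proved that it is enough for the ordinary one-point trace functions to span a modular invariant space \cite{WY}. Dong, Ren, Xu and Zhu proved that it is enough for $V$ to be unitary \cite{DRXZ}. The first two conditions exclude certain non-split extensions or logarithms in advance, and the third requires a positive definite invariant Hermitian form.

Each triplet algebra has an irreducible module of negative conformal weight. On the other hand, much of the theory of rational vertex operator algebras is developed under the assumption that $V$ is \emph{positive}, that is, all irreducible modules other than $V$ have positive conformal weight. This leads to the question of whether an irrational $V$ can be positive. Positivity is a condition on finitely many numbers attached to irreducible modules, and it says nothing directly about extensions. As far as we know, the question has not been answered before. We answer it by showing that a positive $V$ is always rational (see Theorem \ref{main}). Together with \cite{DGRZ}, this gives a criterion for rationality in which the radical of $A(V)$ plays no role (see Corollary \ref{zhu}).

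The proof has two steps. We first show that the module category of a positive $V$ is rigid (see Theorem \ref{rigid}). We then show that, whenever the module category is rigid, some irreducible module of least conformal weight is projective (see Theorem \ref{proj}). For a positive $V$ this module can only be $V$, and a rigid category with projective unit is semisimple.

Both steps compare the expansions of a two-point function on a torus along its two cycles. This method is due to Moore and Seiberg \cite{MS} and Huang \cite{H2}. McRae \cite{Mc} extended it to non-semisimple categories, and proved rigidity when the $S$-transformation of the vacuum character involves no pseudo-traces. We allow pseudo-traces, and control their leading terms through the growth of characters. The second step also uses open Hopf link operators of projective objects, which were studied by Gainutdinov and Runkel \cite{GR1}, \cite{GR2}. They proved that a factorizable finite tensor category over $\C$ has a simple projective object. Theorem \ref{proj} locates such an object by its conformal weight.

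Section 2 collects the results on tensor products and pseudo-traces that we use. Section 3 contains the growth estimate and the identity for two-point functions. Rigidity is proved in Section 4, and rationality in Section 5.

\section{Preliminaries}

\subsection{Basics}
Throughout the paper, $(V,Y,\1,\omega)$ is a simple $C_2$-cofinite vertex operator algebra over $\C$ of central charge $c$. We assume that $V$ is of CFT type, so that $V=\bigoplus_{n\geq 0}V_n$ and $V_0=\C\1$. We write $Y(v,z)=\sum_n v_{(n)}z^{-n-1}$ and $L(n)=\omega_{(n+1)}$. We set $o(v)=v_{(\wt v-1)}$ for homogeneous $v$, and extend this linearly.

Let $\cC$ be the category of grading-restricted generalized $V$-modules. An object $X$ of $\cC$ is the direct sum of finite dimensional generalized eigenspaces $X_{[r]}$ of $L(0)$. We denote its contragredient by $X'$ and the projection onto $X_{[r]}$ by $\pi_r$. The nilpotent part $L_{\rm nil}$ of $L(0)$ and the operator $\theta_X=e^{2\pi iL(0)}$ are endomorphisms of $X$ which are natural in $X$. For an irreducible module $M$, let $h_M$ be its conformal weight, i.e., its lowest $L(0)$-eigenvalue.

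\begin{theorem}[\cite{H3}, \cite{Mi}]\label{finite}
The category $\cC$ is a finite abelian category: its objects have finite length, it has finitely many irreducible objects $M$ up to isomorphism, and each of these has a projective cover $P_M$. The numbers $c$ and $h_M$ are rational. Every finitely generated weak $V$-module belongs to $\cC$.
\end{theorem}

In particular, if $\cC$ is semisimple, then every weak $V$-module is a direct sum of irreducible ordinary modules. In this case $V$ is regular, and hence rational \cite{DLM}.

Let $h_{\min}$ be the least of the numbers $h_M$. We call $V$ \emph{positive} if $h_M>0$ for every irreducible module $M\not\cong V$. Since $V'$ is irreducible of conformal weight $0$, a positive $V$ is self-dual. \emph{From now on we assume that $V\cong V'$.}

\subsection{Tensor products}
By \cite{H3} and \cite{HLZ}, $\cC$ is a braided tensor category with unit $V$ and right exact tensor product $\bt$. We suppress the associativity and unit isomorphisms. Intertwining operators are allowed to involve logarithms. We use the following properties (see \cite{HLZ}, and also \cite{ALSW}, \cite{Mc}).

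\smallskip\noindent
(T1) There is an intertwining operator $\Y_\bt$ of type $\binom{W_1\bt W_2}{W_1\,W_2}$ whose coefficients span $W_1\bt W_2$. The map $g\mapsto \Y_g=g\circ\Y_\bt$ is a bijection from $\Hom(W_1\bt W_2,W_3)$ onto the space of intertwining operators of type $\binom{W_3}{W_1\,W_2}$.

\noindent
(T2) There is a natural isomorphism $b:W_1\bt W_2\to W_2\bt W_1$, the inverse braiding, such that
$$b(\Y_\bt(w_1,z)w_2)=e^{zL(-1)}\Y_\bt(w_2,e^{-\pi i}z)w_1.$$
(T3) There are isomorphisms $\Hom(A\bt W,V)\cong\Hom(A,W')$, natural in $A$ and $W$.

\smallskip
Let $e_W:W'\bt W\to V$ be the morphism corresponding to $1_{W'}$ in (T3). Set
$$\tilde e_W=e_W\circ(1_{W'}\bt\theta_W^{-1})\circ b:\ W\bt W'\to V.$$

\begin{lemma}\label{perfect}
Every morphism $g:A\bt W'\to V$ is of the form $\tilde e_W\circ(\hat g\bt 1_{W'})$ for some $\hat g:A\to W$.
\end{lemma}
\pf By (T3), $g\circ b^{-1}$ corresponds to a morphism $W'\to A'$. This is the contragredient of a morphism $g_0:A\to W$, so $g\circ b^{-1}=e_W\circ(1_{W'}\bt g_0)$. By the naturality of $b$, we may take $\hat g=\theta_W\circ g_0$.
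\qed

\subsection{Pseudo-trace functions}
We follow \cite{Mi}, \cite{AN} and \cite{H4}. A \emph{trace datum} consists of an object $X$ of $\cC$, a finite dimensional associative algebra $E$ acting on $X$ from the right by $V$-module endomorphisms, and a symmetric linear function $\phi$ on $E$, such that $X$ is projective over $E$. We denote the datum simply by $X$. For an endomorphism $\alpha$ of a finitely generated projective $E$-module, $\tr^\phi\alpha$ is the value of $\phi$ on the Hattori--Stallings trace of $\alpha$. Any object of $\cC$ is a trace datum with $E=\C$ and $\phi={\rm id}$. We call such a datum \emph{ordinary}.

Let $U=\exp(\sum_{j\geq1}a_jL(j))$ be the operator attached to the change of coordinate $u\mapsto e^u-1$. It acts invertibly on each object of $\cC$, commutes with morphisms, and satisfies
$$U\1=\1,\qquad UL(-1)=(L(-1)+L(0))U.$$
Set $L=L(0)-c/24$. For a trace datum $X$, an $E$-linear morphism $g:N\bt X\to X$, a vector $n\in N$ and $\beta>0$, define
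$$Z_X(g;n,\beta)=\sum_r\tr^\phi_{X_{[r]}}\pi_r\Y_g(Un,1)e^{-\beta L}.$$
Since $\Y_g((L(-1)+L(0))n,1)=[L(0),\Y_g(n,1)]$, we have
\begin{equation}\label{transl}
Z_X(g;L(-1)n,\beta)=0.
\end{equation}
When $N=V$, the morphism $g$ is an $E$-linear endomorphism $f$ of $X$, and $\Y_f=f\circ Y_X$. For an ordinary datum $Q$, we write $Z_Q(v,\beta)=Z_Q(1_Q;v,\beta)$ and $\chi_Q(\beta)=Z_Q(\1,\beta)$.

Next, let $\tilde X$ be an object of $\cC$ with a right action of $E$, not necessarily projective over $E$. Let $g_1:W_1\bt\tilde X\to X$ and $g_2:W_2\bt X\to\tilde X$ be $E$-linear morphisms. For $w_1\in W_1$ and $w_2\in W_2$, consider
$$G_X(g_1,g_2;w_1,w_2;u,\beta)=\tr^\phi_X\,\Y_{g_1}(Uw_1,1)e^{-uL}\Y_{g_2}(Uw_2,1)e^{-(\beta-u)L}.$$
This is a double series, indexed by the weights of $X$ and of $\tilde X$.

The following theorem is the convergence and genus-one associativity of these series. It was proved by Huang \cite{H1} in the rational case and by Fiordalisi \cite{F} in general. See also \cite{H4} and \cite{GZ}.

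\begin{theorem}\label{conv}
(1) The series $Z_X(g;n,\beta)$ converges absolutely for $\beta>0$.\\
(2) The series $G_X(g_1,g_2;w_1,w_2;u,\beta)$ converges absolutely to a holomorphic function of $u$ on the strip $0<{\rm Re}\,u<\beta$.\\
(3) For sufficiently small $u$ in this strip, with the principal value of $\log u$,
$$G_X(g_1,g_2;w_1,w_2;u,\beta)=\sum_rZ_X\big(g_1\circ(1_{W_1}\bt g_2);\pi_r\Y_\bt(w_1,u)w_2,\beta\big),$$
and the right side converges absolutely.
\end{theorem}

For $\beta>0$, we set
$$\tb=\frac{4\pi^2}{\beta},\qquad \sigma=\frac{2\pi i}{\beta},\qquad \log\sigma=\log\frac{2\pi}{\beta}+\frac{\pi i}{2}.$$
Let $Q$ be an object of $\cC$. A pair $(X,f)$, consisting of a trace datum and an $E$-linear endomorphism of it, is called an \emph{$S$-transform} of $Q$ if
\begin{equation}\label{S}
Z_Q(v,\beta)=Z_X(f;\sigma^{L(0)}v,\tb)\qquad\text{for all }v\in V,\ \beta>0.
\end{equation}
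Modular invariance \cite{Mi}, \cite{H4} says that the left side of (\ref{S}) is a finite linear combination of functions of the form on the right side. Taking the direct sum of the data involved, we obtain the following statement.

\begin{theorem}\label{modular}
Every object of $\cC$ has an $S$-transform.
\end{theorem}

\begin{remark}
In the notation of \cite{H1} and \cite{H4}, we have $q_\tau=e^{-\beta}$, $u=2\pi i(z_1-z_2)$ and $\mathcal U(1)=U(2\pi i)^{L(0)}$. Our form of the two-point function is obtained from theirs by the identity $\Y(e^{uL(0)}w,e^u)=e^{uL(0)}\Y(w,1)e^{-uL(0)}$.
\end{remark}

\section{$S$-transforms and tensor products}
In this section, we establish two properties of $S$-transforms. Neither positivity nor rigidity is assumed.

\subsection{Growth of characters}
We first evaluate pseudo-trace functions at the vacuum vector. Sums over $M$ run over the isomorphism classes of irreducible modules.

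\begin{lemma}\label{vacuum}
Let $X$ be a trace datum and $f$ an $E$-linear endomorphism of $X$. Then $\Hom(P_M,X)$ is a projective $E$-module for every $M$, and
$$Z_X(f;\1,\beta)=\sum_Mp_M^f(\beta)\chi_M(\beta),$$
where $p^f_M$ is the polynomial $p_M^f(\beta)=\tr^\phi_{\Hom(P_M,X)}fe^{-\beta L_{\rm nil}}$. If $M$ is not a composition factor of $f(X)$, then $p_M^f=0$.
\end{lemma}
\pf The functor $X\mapsto X_{[r]}$ is exact, so by Theorem \ref{finite} it is represented by a projective object. Evaluating it on irreducible modules determines this object, and gives a natural isomorphism
\begin{equation}\label{weight}
X_{[r]}\cong\bigoplus_M\Hom(P_M,X)^{\oplus\dim M_{[r]}}.
\end{equation}
By naturality, (\ref{weight}) commutes with $E$, $f$ and $L_{\rm nil}$. Taking $r=h_M$ shows that $\Hom(P_M,X)$ is projective over $E$. Since $e^{-\beta L}=e^{-\beta(r-c/24)}e^{-\beta L_{\rm nil}}$ on $X_{[r]}$, the formula follows by summing over $r$. If $M$ is not a composition factor of $f(X)$, then $\Hom(P_M,f(X))=0$, so $f$ acts as zero on $\Hom(P_M,X)$.
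\qed

\begin{proposition}\label{growth}
Let $Q$ be an object of $\cC$ which has every irreducible module as a composition factor, and let $(X,f)$ be an $S$-transform of $Q$. Then $p^f_M\neq0$ for some irreducible module $M$ with $h_M=h_{\min}$.
\end{proposition}
\pf Choose an irreducible module $M_0$ of conformal weight $h_{\min}$. Apply Theorem \ref{modular} and Lemma \ref{vacuum} to $M_0$, with $\beta$ and $\tb$ interchanged. This gives polynomials $q_M$ such that
$$\chi_{M_0}(\tb)=\sum_Mq_M(\beta)\chi_M(\beta).$$
The $q_M$ are bounded on $0<\beta\leq1$, and $0<\chi_M(\beta)\leq\chi_Q(\beta)$. Hence there is a constant $C>0$ such that, for $0<\beta\leq 1$,
$$e^{\tb(c/24-h_{\min})}\leq\chi_{M_0}(\tb)\leq C\chi_Q(\beta)=C\sum_Mp^f_M(\tb)\chi_M(\tb).$$
As $\tb\to\infty$, each term with $h_M>h_{\min}$ on the right is $o(e^{\tb(c/24-h_{\min})})$. Therefore some term with $h_M=h_{\min}$ is nonzero.
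\qed

\subsection{Two-point functions}
For objects $W$ and $X$ of $\cC$, define
\begin{align*}
\mu_W&=1_W\bt e_W:\ (W\bt W')\bt W\to W,\\
k_{W,X}&=\theta_X\circ(e_W\bt1_X)\circ(1_{W'}\bt\theta_{W\bt X}^{-1}):\ (W'\bt W)\bt X\to X.
\end{align*}
The morphism $k_{W,X}$ is natural in $X$. In particular, it is $E$-linear when $X$ is a trace datum. Since $\theta_V=1$, we have
\begin{equation}\label{kV}
k_{W,V}\circ b=\tilde e_W.
\end{equation}

The next result is a version for pseudo-traces of the Moore--Seiberg identity used in \cite{H2} and \cite{Mc}.

\begin{proposition}\label{loop}
Let $W$ and $Q$ be objects of $\cC$, and let $(X,f)$ be an $S$-transform of $Q$. Regard $W\bt Q$ as an ordinary datum. Then, for all $n\in W\bt W'$ and $\beta>0$,
\begin{equation}\label{MS}
Z_{W\bt Q}(\mu_W\bt1_Q;n,\beta)=Z_X(f\circ k_{W,X};\sigma^{L(0)}b(n),\tb).
\end{equation}
\end{proposition}
\pf Fix $\beta>0$ and homogeneous vectors $w\in W$, $w'\in W'$. Set $\tilde w=\sigma^{L(0)}w$ and $\tilde w'=\sigma^{L(0)}w'$. We consider two functions, with intermediate modules $W\bt Q$ and $W\bt X$ respectively:
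\begin{align*}
F(u)&=G_Q(e_W\bt1_Q,1_{W\bt Q};w',w;u,\beta),\\
\tilde F(u)&=G_X(f\circ(e_W\bt1_X),1_{W\bt X};\tilde w',\tilde w;\sigma u,\tb).
\end{align*}
By Theorem \ref{conv}(2), $F$ is holomorphic for $0<{\rm Re}\,u<\beta$, and $\tilde F$ is holomorphic for $-2\pi<{\rm Im}\,u<0$. These two strips meet in an open rectangle $R$, which has $0$ and $\beta$ among its corners. We will use the identity
\begin{equation}\label{scale}
\Y_\bt(\tilde w',\sigma z)\tilde w=\sigma^{L(0)}\Y_\bt(w',z)w,\qquad\log(\sigma z)=\log\sigma+\log z.
\end{equation}

We first compare $F$ and $\tilde F$ near the corner $0$. For $u\in R$ we have $-\pi/2<\arg u<0$, so $\log\sigma+\log u$ is the principal logarithm of $\sigma u$. For small $u\in R$, Theorem \ref{conv}(3) and (\ref{scale}) give
\begin{align*}
F(u)&=\sum_rZ_Q(\pi_r\Y_{e_W}(w',u)w,\beta),\\
\tilde F(u)&=\sum_rZ_X(f;\sigma^{L(0)}\pi_r\Y_{e_W}(w',u)w,\tb).
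\end{align*}
These series agree term by term by (\ref{S}). Hence $F=\tilde F$ on all of $R$.

We now expand both functions near the corner $\beta$. Write $u=\beta-s$, where $s$ is small and $0<\arg s<\pi/2$. The function $F$ is defined by ordinary traces. Permuting the factors cyclically in each term of the double series, we get
$$F(\beta-s)=G_{W\bt Q}(1_{W\bt Q},e_W\bt1_Q;w,w';s,\beta).$$
By Theorem \ref{conv}(3),
\begin{equation}\label{left}
F(\beta-s)=\sum_rZ_{W\bt Q}(\mu_W\bt1_Q;\pi_r\Y_\bt(w,s)w',\beta).
\end{equation}

For $\tilde F$, write $\sigma u=2\pi i+t$, where $t=-\sigma s$. The principal logarithm of $t$ is $\log\sigma+\log s-\pi i$. In the series for $\tilde F$, the summand $2\pi i$ contributes $e^{-2\pi iL}$ on $W\bt X$ and $e^{2\pi iL}$ on $X$. The factors involving $c$ cancel, and $\theta_X$ commutes with $f$ and $E$. Thus
$$\tilde F(\beta-s)=G_X(f\circ k_{W,X},1_{W\bt X};\tilde w',\tilde w;t,\tb).$$
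Applying Theorem \ref{conv}(3) and (\ref{scale}), and then (T2) and (\ref{transl}), we obtain
\begin{align}
\tilde F(\beta-s)&=\sum_rZ_X(f\circ k_{W,X};\sigma^{L(0)}\pi_r\Y_\bt(w',e^{-\pi i}s)w,\tb)\notag\\
&=\sum_rZ_X(f\circ k_{W,X};\sigma^{L(0)}b(\pi_r\Y_\bt(w,s)w'),\tb).\label{right}
\end{align}

In both (\ref{left}) and (\ref{right}), the $r$-th term is $s^{r-\wt w-\wt w'}$ times a polynomial in $\log s$. The degrees of these polynomials are bounded, and the weights $r$ form a discrete set of real numbers which is bounded below. Since the two series have the same sum for small $s$, their coefficients agree. So (\ref{MS}) holds whenever $n$ is a coefficient of $\Y_\bt(w,s)w'$. By (T1), such vectors span $W\bt W'$.
\qed

\section{Rigidity for positive vertex operator algebras}
In this section, we prove that $\cC$ is rigid when $V$ is positive. The module $X$ in an $S$-transform need not be semisimple, so we work on its generalized weight space $X_{[0]}$.

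\subsection{A criterion for rigidity}
For objects $W$ and $N$ of $\cC$, set $[W,N]=(W\bt N')'$. By (T3), there are natural isomorphisms
$$\Hom(A\bt W,N)\cong\Hom(A\bt W\bt N',V)\cong\Hom(A,[W,N]).$$
Let $\Psi_{N,W}:N\bt W'\to[W,N]$ be the morphism corresponding to $1_N\bt e_W$, and let $K_{N,W}$ be its kernel. A morphism $j:A\to N\bt W'$ has image in $K_{N,W}$ if and only if
\begin{equation}\label{kernel}
(1_N\bt e_W)\circ(j\bt1_W)=0.
\end{equation}
McRae \cite{Mc} also approaches rigidity through the morphism $\Psi_{W,W}$. We need the following criterion.

\begin{lemma}\label{criterion}
If $\tilde e_W(K_{W,W})=0$ for every object $W$ of $\cC$, then $\cC$ is rigid.
\end{lemma}
\pf We first show that $\Psi_{N,W}$ is injective for all $N$ and $W$. Let $j:K_{N,W}\to N\bt W'$ be the inclusion, and set $H=(N\bt W')'$. By Lemma \ref{perfect}, there is a morphism $\hat g:H\bt N\to W$ such that
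$$e_{N\bt W'}=\tilde e_W\circ(\hat g\bt1_{W'}).$$
Set $j_1=(\hat g\bt1_{W'})\circ(1_H\bt j)$, a morphism from $H\bt K_{N,W}$ to $W\bt W'$. Then
$$(1_W\bt e_W)\circ(j_1\bt1_W)=\hat g\circ\big(1_H\bt((1_N\bt e_W)\circ(j\bt1_W))\big)=0.$$
By (\ref{kernel}), the image of $j_1$ lies in $K_{W,W}$. The hypothesis now gives
$$e_{N\bt W'}\circ(1_H\bt j)=\tilde e_W\circ j_1=0.$$
Under (T3), the left side corresponds to the contragredient of $j$. Hence $j=0$, and $\Psi_{N,W}$ is injective.

It follows that the length of $N\bt W'$ is at most the length of $[W,N]$, which equals the length of $W\bt N'$. Interchanging $N$ and $W$ gives the opposite inequality. Therefore $\Psi_{N,W}$ is an isomorphism.

Let $\eta_W:V\to W\bt W'$ be the composition of $\Psi_{W,W}^{-1}$ with the morphism $V\to[W,W]$ corresponding to $1_W$. By construction,
\begin{equation}\label{zigzag}
\mu_W\circ(\eta_W\bt1_W)=1_W.
\end{equation}
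Set $\zeta=(e_W\bt1_{W'})\circ(1_{W'}\bt\eta_W)$. By (\ref{zigzag}), we have $e_W\circ(\zeta\bt1_W)=e_W$, so $\zeta=1_{W'}$ by (T3). Thus $W'$ is a left dual of $W$. Since $\cC$ is braided, it is also a right dual.
\qed

\subsection{The weight zero space}
Let $N$ be an object of $\cC$, and let $k_X:N\bt X\to X$ be a family of morphisms which is natural in $X$. For $n\in N$, let $o_k(n)$ be the restriction of $\pi_0\Y_{k_X}(n,1)$ to $X_{[0]}$. This is a natural endomorphism of the functor $X\mapsto X_{[0]}$.

\begin{lemma}\label{unit}
Suppose that $V$ is positive. Let $K$ be a submodule of $N$ on which $k_V:N\to V$ is nonzero. Then there is a vector $m\in K$ such that $o_k(m)$ is the identity on $X_{[0]}$ for every object $X$ of $\cC$.
\end{lemma}
\pf Since $V$ is simple, there is a vector $n\in K$ with $k_V(n)=\1$. Then $o_k(n)$ is the identity on $V_{[0]}$. By positivity, $M_{[0]}=0$ for every other irreducible module $M$. Using a composition series of $X$, we see that $o_k(n)$ is unipotent on $X_{[0]}$. In particular, it has an inverse, which is also natural in $X$.

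We next show that this inverse is the zero mode of a vector of $V$. Choose $p\in(P_V)_{[0]}$ mapping to $\1\in V$. Evaluation at $p$ is a natural transformation $\Hom(P_V,X)\to X_{[0]}$ between exact functors. By positivity it is bijective for irreducible $X$, and hence it is bijective for all $X$. The vector $p$ generates $P_V$, so $P_V$ is spanned by the vectors $v_{(j)}p$ with $v\in V$ and $j\in\Z$ \cite[Proposition 4.5.6]{LL}. Thus $o_k(n)^{-1}p=o(v)p$ for some $v\in V$. Every vector of $X_{[0]}$ is the image of $p$ under a morphism $P_V\to X$. It follows that $o_k(n)^{-1}=o(v)$ on $X_{[0]}$ for all $X$.

Finally, we use the product of Frenkel and Zhu \cite{FZ},
$$a*n=\Res_x\frac{(1+x)^{\wt a}}{x}Y_N(a,x)n,$$
defined for homogeneous $a\in V$ and extended linearly. The Jacobi identity gives
$$\Y_{k_X}(a*n,1)=\sum_{j\geq0}a_{(\wt a-1-j)}\Y_{k_X}(n,1)+\sum_{j\geq0}\Y_{k_X}(n,1)a_{(\wt a+j)}.$$
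By positivity, $X$ has no negative weights. After restricting to $X_{[0]}$ and applying $\pi_0$, only the term $j=0$ of the first sum remains. Hence $o_k(a*n)=o(a)o_k(n)$, and $m=v*n\in K$ has the required property.
\qed

\begin{theorem}\label{rigid}
If $V$ is positive, then $\cC$ is rigid.
\end{theorem}
\pf Let $Q$ be the direct sum of all irreducible modules, and let $(X,f)$ be an $S$-transform of $Q$. By positivity, $V$ is the only irreducible module of conformal weight $h_{\min}=0$. So $p_V^f\neq0$ by Proposition \ref{growth}. By (\ref{weight}),
\begin{equation}\label{pV}
p^f_V(\tb)=\tr^\phi_{X_{[0]}}fe^{-\tb L_{\rm nil}}.
\end{equation}

Fix an object $W$ of $\cC$. Set $k_X=k_{W,X}$ and $K=b(K_{W,W})\subset W'\bt W$. By (\ref{kernel}), the intertwining operator attached to $\mu_W\bt1_Q$ vanishes on $K_{W,W}$. Hence the left side of (\ref{MS}) is zero for $n\in K_{W,W}$. The operators $\sigma^{L(0)}$ and $U$ map $K$ bijectively onto itself, so
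$$\sum_{r\geq0}e^{-\tb r}\,\tr^\phi_{X_{[r]}}f\pi_r\Y_{k_X}(m,1)e^{-\tb L_{\rm nil}}=0$$
for all $m\in K$ and $\tb>0$. The term $r=0$ is a polynomial in $\tb$, while the sum of the other terms tends to $0$ as $\tb\to\infty$. Therefore
\begin{equation}\label{zero}
\tr^\phi_{X_{[0]}}f\,o_k(m)e^{-\tb L_{\rm nil}}=0\qquad\text{for all }m\in K,\ \tb>0.
\end{equation}

Suppose that $k_V(K)\neq0$. Take $m\in K$ as in Lemma \ref{unit}. Then (\ref{pV}) and (\ref{zero}) give $p_V^f=0$, a contradiction. Thus $k_V(K)=0$, which by (\ref{kV}) means that $\tilde e_W(K_{W,W})=0$. The theorem now follows from Lemma \ref{criterion}.
\qed

\section{Rationality of positive vertex operator algebras}

\subsection{Modules of least conformal weight}
In this subsection, we assume that $\cC$ is rigid, but not that $V$ is positive. By (T3), the left dual of $W$ is $W'$ with evaluation $e_W$. Let $\eta_W$ be the coevaluation, so that (\ref{zigzag}) holds. Define
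$$\Phi_{W,X}=k_{W,X}\circ((b\circ\eta_W)\bt1_X):\ X\to X.$$
This is the open Hopf link operator. We only need two of its properties, both clear from the definition: it is natural in $X$, and it factors through $W'\bt W\bt X$.

\begin{proposition}\label{verlinde}
If $(X,f)$ is an $S$-transform of $Q$, then $(X,f\circ\Phi_{W,X})$ is an $S$-transform of $W\bt Q$.
\end{proposition}
\pf Take $n=\eta_W(v)$ in (\ref{MS}), where $v\in V$. By (\ref{zigzag}), the left side is $Z_{W\bt Q}(v,\beta)$. The right side is $Z_X(f\circ\Phi_{W,X};\sigma^{L(0)}v,\tb)$.
\qed

\medskip
Recall that, in a rigid abelian tensor category, the tensor product of a projective object with any object, on either side, is projective \cite[Proposition 4.2.12]{EGNO}.

\begin{theorem}\label{proj}
Let $V$ be a simple self-dual $C_2$-cofinite vertex operator algebra of CFT type such that $\cC$ is rigid. Then there is an irreducible $V$-module of conformal weight $h_{\min}$ which is projective in $\cC$.
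\end{theorem}
\pf Set $P=\bigoplus_MP_M$. Let $(X,f)$ be an $S$-transform of $V$, and write $\Phi=\Phi_{P,X}$. By Fitting's lemma, there is an integer $l\geq1$ such that $\Phi$ is invertible on the submodule $X_1=\Phi^l(X)$.

We claim that every composition factor $M$ of $X_1$ is projective. By naturality, $\Phi$ induces the endomorphism $\Phi_{P,M}$ on the subquotient $M$, so $\Phi_{P,M}$ is invertible. It factors through the projective object $P'\bt P\bt M$. Hence $M$ is a direct summand of this object, which proves the claim.

By Proposition \ref{verlinde}, $(X,f\Phi^l)$ is an $S$-transform of $P^{\bt l}$. Since $P$ maps onto $V$, the module $P^{\bt l}$ maps onto $P$. So it has every irreducible module as a composition factor. By Proposition \ref{growth} and Lemma \ref{vacuum}, some irreducible module $M$ with $h_M=h_{\min}$ is a composition factor of $f\Phi^l(X)$. By naturality, $f$ commutes with $\Phi$, so $f\Phi^l(X)\subset X_1$. By the claim, $M$ is projective.
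\qed

\subsection{Rationality}
We now combine the two steps.

\begin{theorem}\label{main}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type. Suppose that every irreducible $V$-module not isomorphic to $V$ has positive conformal weight. Then $V$ is self-dual, rational and regular.
\end{theorem}
\pf We have seen in Section 2 that $V$ is self-dual. By Theorem \ref{rigid}, $\cC$ is rigid. The only irreducible module of conformal weight $h_{\min}$ is $V$, so $V$ is projective by Theorem \ref{proj}. Then every object $W\cong W\bt V$ of $\cC$ is projective, and $\cC$ is semisimple. By Theorem \ref{finite}, $V$ is regular, and hence rational.
\qed

\begin{corollary}\label{zhu}
Let $V$ be any simple, finitely strongly generated vertex operator algebra of CFT type such that $A(V)$ is finite dimensional. Suppose that the class of $\omega$ acts by a scalar with positive real part on every simple $A(V)$-module not isomorphic to $V_0$. Then $V$ is $C_2$-cofinite and rational. In particular, $A(V)$ is semisimple.
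\end{corollary}
\pf By \cite[Theorem 1]{DGRZ}, a simple, finitely strongly generated vertex operator algebra of CFT type with $\dim A(V)<\infty$ is $C_2$-cofinite. The simple $A(V)$-modules are the lowest weight spaces of the irreducible $V$-modules, and the class of $\omega$ acts on them by the conformal weights \cite{Z}. These weights are rational by Theorem \ref{finite}, so $V$ is positive. By Theorem \ref{main}, $V$ is rational, and then $A(V)$ is semisimple \cite{Z}.
\qed

\begin{remark}
(1) A single module of negative conformal weight is enough for rationality to fail. The irrational triplet algebra of central charge $-2$ has four irreducible modules, of conformal weights $0$, $1$, $-1/8$ and $3/8$ \cite{AM}. The module of weight $-1/8$ is projective, in agreement with Theorem \ref{proj}.

(2) Simplicity cannot be dropped. Let $V^0$ be the simple affine vertex operator algebra of $sl_2$ at level $4$, and let $V^1$ be its irreducible module of conformal weight $1$. The square-zero extension $V^0\oplus V^1$ is $C_2$-cofinite, of CFT type and not rational. Its irreducible modules are those of $V^0$, and all of them except $V^0$ have positive conformal weight.

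(3) The proof of Theorem \ref{main} uses strict positivity. It does not treat the case in which $h_{\min}=0$ and a second irreducible module has conformal weight $0$.
\end{remark}

\end{document}
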